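\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Transverse linear stability of internal solitary waves in 3D}
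\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small internal solitary waves of the first mode in a continuously stratified fluid are linearly stable under three-dimensional perturbations, for the full Euler equations with a rigid lid. The linearized group grows at most polynomially in $L^2$, so its generator has no spectrum off the imaginary axis. Near the wave, a localized perturbation converges to a phase shift that spreads along the crest. The proof combines exponential weights with the KP-II approximation. Because the rigid lid transmits pressure ahead of the wave, the weighted space has to be enlarged by a potential flow. Besides the two resonant curves of the KP-II line soliton, there is then a third curve $\lambda\simeq-c|\eta|$, where $c$ is the wave speed and $\eta$ is the transverse wave number.
\end{abstract}

\maketitle
\tableofcontents

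\section{Introduction}
\label{sec:intro}
The subject of this paper is the stability of internal solitary waves for the Euler equations of a stratified fluid between two rigid planes,
\begin{equation}
\label{eq:Euler}
\left\{\begin{aligned}
& m(\theta)(\pd_t\mathbf{u}+\mathbf{u}\cdot\nabla\mathbf{u})+\nabla\mathsf{P}=-\rho(\theta)e_3,\\
& \pd_t\theta+\mathbf{u}\cdot\nabla\theta=0,\quad \operatorname{div}\mathbf{u}=0,\quad \mathbf{u}_3|_{z=0,1}=0,
\end{aligned}\right.
\qquad (x,y,z)\in\R^2\times(0,1).
\end{equation}
Here $\theta$ is the height of a fluid particle in the state of rest, $\rho$ is the density profile, and gravity is normalized to $1$. We assume that $m$ and $\rho$ are smooth on $[0,1]$ and that
$$m>0,\qquad N:=-\rho'>0 .$$
The choice $m=\rho$ gives the exact equations, and $m=1$ gives the Boussinesq approximation.

Let $\mathsf{C}$ be a positive function on $[0,1]$ and put $\fm=m\mathsf{C}^2$. The pair $\Theta=z-\zeta(x,z)$, $U=\mathsf{C}(\Theta)(-\Theta_z,0,\Theta_x)$ is a steady solution of \eqref{eq:Euler} if $\zeta$ solves the Dubreil-Jacotin--Long equation
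\begin{equation}
\label{eq:DJL}
\Delta\zeta+\frac{\fm'}{\fm}(z-\zeta)\Bigl(\zeta_z-\frac12|\nabla\zeta|^2\Bigr)+\frac{N}{\fm}(z-\zeta)\,\zeta=0,\qquad \zeta|_{z=0,1}=0 .
\end{equation}
Its pressure is $\mathsf{P}=\mathsf{H}(\Theta)-\frac12\fm(\Theta)|\nabla\Theta|^2-\rho(\Theta)z$, where $\mathsf{H}'(\theta)=\frac12\fm'(\theta)-\theta N(\theta)$. For $\zeta=0$ this is the hydrostatic pressure. When $\mathsf{C}\equiv c$, a solution decaying as $x\to\pm\infty$ is a solitary wave of speed $c$, seen in the frame that moves with it. Such waves were described by Benjamin \cite{Be} and constructed in \cite{Am,BBT,Ki,Tu}, among other works.

Their stability is much less understood. The closest earlier work that we know is that of Klaiber \cite{Kl}. For perturbations independent of $y$, he showed that the Evans functions of finite-dimensional truncations of the eigenvalue problem have no small unstable zeros when the wave is small. For two-layer fluids, Chen and Walsh \cite{CW} proved conditional orbital stability in two dimensions in the presence of surface tension, and Kataoka \cite{Ka} obtained a criterion for transverse instability of waves of finite amplitude by asymptotic analysis. Long, weakly transverse internal waves are formally governed by the KP-II equation, whose line solitons are stable \cite{APS,Miz}. One therefore expects small solitary waves of \eqref{eq:Euler} to be stable under three-dimensional perturbations. We prove this at the linear level, for all transverse wave numbers and without truncation.

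A solitary wave of the first mode outruns every linear internal wave. Hence the weight $e^{ax}$ of Pego and Weinstein \cite{PW} turns the separation of radiation from the wave into damping. Mizumachi and Shimabukuro \cite{MS} used this for line solitary waves of the Benney--Luke equation. They found a curve of resonant eigenvalues through $0$, excluded all other unstable spectrum by comparison with the linearized KP-II operator, and described the motion of the crest by a damped wave equation. Their scheme is the basis of the present paper. It has been carried out for irrotational surface waves by Rousset and Sun \cite{RS}, following the two-dimensional theory of Pego and Sun \cite{PS}. See also \cite{Ya} for lattices.

For \eqref{eq:Euler} there is an obstruction. Under a rigid lid, the depth-averaged pressure solves a Poisson equation in $(x,y)$. A localized disturbance with transverse wave number $\eta$ thus creates a potential flow of size $e^{-|\eta|x}$ ahead of the wave, and this flow is not in the weighted space when $|\eta|<a$. We add its amplitude as one more unknown. The result is a third resonant curve (Theorem~\ref{thm:modes}). Its coupling to the other two is weak for small waves, but it could still dominate their damping rate, which is only $O(\eta^2)$. We show that the dangerous terms vanish exactly. The reason is that the wave can be translated, rotated, sped up, and placed on a weak shear flow. This leads to the asymptotics of localized perturbations (Theorem~\ref{thm:dynamics}) and to stability in the unweighted space (Theorem~\ref{thm:spectrum}). The infinitely many vertical modes and the vorticity are handled together by one weighted energy estimate. Energy estimates in weighted spaces also play a central role in \cite{RS}.

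We end with some notation. Let $\Omega=\R\times(0,1)$, let $\eps$ be the small parameter of Proposition~\ref{prop:wave}, and put
$$\chi(x)=e^{-3\eps|x|/8},\qquad Q(X)=\tfrac12\sech^2(X/2),\qquad\text{so that}\quad Q''=Q-3Q^2 .$$
We write $L^2_a=L^2(e^{2ax})$. Norms in $x$ are taken with the measure $\eps\,dx$, so they do not change under the scaling $X=\eps x$. A function $f$ on $\Omega$ is \emph{localized} if $\chi^{-1}f\in H^1(\Omega)$. The letters $C$ and $\gamma$ denote positive constants that may change from line to line, and $A\lesssim B$ means $A\le CB$.

\section{Statement of the result}
\label{sec:statement}
Let $c_0$ be the largest number for which
$$(m\phi')'+c_0^{-2}N\phi=0,\qquad \phi(0)=\phi(1)=0$$
has a nontrivial solution. Normalize $\phi>0$ by $\int_0^1m\phi^2=1$, and put
$$I=\int_0^1m\phi'^2=c_0^{-2}\int_0^1N\phi^2,\qquad d=\frac{c_0}{2I},\qquad \kappa=\int_0^1m\phi'^3 .$$
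Throughout the paper we make the usual assumption $\kappa\ne0$, which says that the quadratic term of the associated KdV equation is present. The following form of the classical existence theorem is proved in Appendix~\ref{sec:app}.

\begin{proposition}
\label{prop:wave}
For small $\eps>0$ there are $c=c_0+d\eps^2+O(\eps^4)$ and a solution $\zeta=\eps^2Z(\eps x,z)$ of \eqref{eq:DJL} with $\mathsf{C}\equiv c$, even in $x$, such that
$$\sum_{|\alpha|\le4}\sup_{\Omega}e^{3|X|/4}\bigl|\pd^\alpha_{X,z}\bigl(Z-2\kappa^{-1}Q(X)\phi(z)\bigr)\bigr|\lesssim\eps .$$
For fixed $\eps$ and $\mathsf{C}_1\in C^\infty([0,1])$, this solution extends to a family of solutions with $\mathsf{C}=c+\delta\mathsf{C}_1$, $|\delta|\ll1$, which is $C^1$ in $\delta$ in the same weighted norm.
\end{proposition}

Let $M=m(\Theta)$, $u=c(\zeta_z,0,-\zeta_x)$ and $U=u-ce_1$. In the moving frame we substitute $\mathbf{u}=U+v$ and $\theta=\Theta-b$ in \eqref{eq:Euler}. The linearized equations for $f=(v,b)$ are
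\begin{equation}
\label{eq:linear}
\left\{\begin{aligned}
& M(\pd_tv+U\cdot\nabla v+v\cdot\nabla U)-m'(\Theta)b\,U\cdot\nabla U+N(\Theta)be_3+\nabla p=0,\\
& \pd_tb+U\cdot\nabla b=v\cdot\nabla\Theta,\qquad \operatorname{div}v=0,\qquad v_3|_{z=0,1}=0 .
\end{aligned}\right.
\end{equation}
They define a group $e^{t\mL}$ on the space $\mX$ of $f\in L^2(\R^2\times(0,1))$ that satisfy the two constraints.

Take the Fourier transform in $y$, put $s=|\eta|$, and write the second velocity component as $i\operatorname{sgn}(\eta)v_2$. Then $\nabla p$ becomes $\nabla_sp=(p_x,sp,p_z)$, and the constraints become
$$\int_\Omega v\cdot\nabla_sq\,dxdz=0\quad\text{for all }q\in C_c^\infty(\overline\Omega).$$
We call such a field $v$ \emph{solenoidal}. It satisfies $\pd_xv_1-sv_2+\pd_zv_3=0$. Let $\mX(s)\subset L^2(\Omega)$ and $\mX_a(s)\subset L^2_a(\Omega)$ be the spaces of $f$ with solenoidal $v$, and let $\mL(s)$ be the generator on $\mX(s)$. The potential flow mentioned in the introduction is
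$$T=m(z)^{-1}e^{-sx}(1,-1,0),$$
which we identify with $(T,0)$. Put
$$\mY(s)=\mX_{\eps/4}(s)\oplus\C T\quad(0\le s\le\eps/8),\qquad \mY(s)=\mX_{\eps/16}(s)\quad(s>\eps/8).$$
In Section~\ref{sec:operator} we construct a group $e^{t\tL(s)}$ on $\mY(s)$ that agrees with $e^{t\mL(s)}$ on $\mX(s)\cap\mY(s)$ for $s>0$.

In the three theorems below, $\eps$ is sufficiently small. The constants may depend on $\eps$, but not on $s$, $\eta$ or $t$.

\begin{theorem}
\label{thm:modes}
There are $s_0,\gamma,C>0$ with the following properties.
\begin{enumerate}
\item If $s\ge s_0$, then $\|e^{t\tL(s)}\|\le Ce^{-\gamma t}$ for $t\ge0$.
\item If $0<s\le s_0$, then $\tL(s)$ has three simple eigenvalues
$$\lambda_+=\overline{\lambda_-}=i\lambda_1s-\lambda_2s^2+O(s^3),\qquad \lambda_3=-cs+O(s^2),$$
with real parts at most $-\gamma s^2$. Their total spectral projection $\widetilde\Pi(s)$ satisfies $\|e^{t\tL(s)}(1-\widetilde\Pi(s))\|\le Ce^{-\gamma t}$ for $t\ge0$.
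\end{enumerate}
Here $\lambda_1>0$, $\lambda_2\in\C$, and as $\eps\to0$,
$$\lambda_1=\frac{c_0\eps}{\sqrt{3I}}(1+o(1)),\qquad \lambda_2=\frac{2c_0}{3\eps}(1+o(1)).$$
\end{theorem}

Next we describe localized perturbations. Let $f_0=\pd_x(u,\zeta)$, and let $f_1=-\pd_\delta(u,\zeta)$ be the derivative along the family of solitary waves with speeds $c+\delta$. The first variation of the energy at the solitary wave is
$$\mE(f)=\int_\Omega\Bigl\{Mu\cdot v+\Bigl(N(\Theta)\zeta-\frac12m'(\Theta)|u|^2\Bigr)b\Bigr\}dxdz .$$
We will see that $\mE(f_1)\ne0$. Put
$$J(f)=\frac{\mE(f)}{\mE(f_1)},\qquad w_t(\eta)=\frac{\Im e^{t(i\lambda_1|\eta|-\lambda_2\eta^2)}}{\lambda_1|\eta|}.$$

\begin{theorem}
\label{thm:dynamics}
Let $f(t)=e^{t\mL}f(0)$ with $f(0)\in\mX$ and $\chi^{-1}f(0)\in L^2$, and let $j(y)=J(f(0)(\cdot,y,\cdot))$. Denote the Fourier transform in $y$ by a hat. Then for $t\ge0$ and almost every $\eta$,
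\begin{equation}
\label{eq:fibre}
\bigl\|\chi\bigl(\hat f(t,\eta)-w_t(\eta)\hat\jmath(\eta)f_0\bigr)\bigr\|_{L^2(\Omega)}\le Ce^{-\gamma\min(\eta^2,1)t}\|\chi^{-1}\hat f(0,\eta)\|_{L^2(\Omega)} .
\end{equation}
If also $\chi^{-1}\pd_yf(0)\in L^2$, then
\begin{equation}
\label{eq:asymp}
\sup_{y\in\R}\bigl\|\chi\bigl(f(t)-(w_t(D_y)j)(y)f_0\bigr)\bigr\|_{L^2(\Omega)}=O(t^{-1/4})\quad\text{as }t\to\infty .
\end{equation}
If moreover $j\in L^1(\R)$, then $w_t(D_y)j\to(2\lambda_1)^{-1}\int_\R j\,dy$ locally uniformly in $y$.
\end{theorem}

Thus, near the wave, the perturbation converges to an infinitesimal translation whose size is determined by the energy added to the wave. The last theorem assumes no localization.

\begin{theorem}
\label{thm:spectrum}
We have $\|e^{t\mL}\|_{B(\mX)}\le C(1+|t|)^3$ for $t\in\R$. In particular, the spectrum of $\mL$ in $\mX$ is contained in $i\R$.
\end{theorem}

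\begin{remark}
We do not claim that the exponent $3$ is optimal, and we do not decide whether $\Im\lambda_2$ vanishes. Nonlinear stability is not addressed.
\end{remark}

\section{The linearized operator in weighted spaces}
\label{sec:operator}
We use the weight $a$ in the two cases
$$\text{(I)}\quad a=\eps/4,\ s\in\C,\ |s|\le\eps/8,\qquad\qquad\text{(II)}\quad a=\eps/16,\ s\ge\eps/8 .$$
The norm of $L^2_a$ is written $\|\cdot\|$. Constants are independent of $\eps$ and $s$ unless we say that $\eps$ is fixed. Put $h=1-m/M$. By Proposition~\ref{prop:wave}, up to the orders of differentiation used below,
\begin{equation}
\label{eq:size}
\begin{aligned}
&\zeta,\ u_1,\ h\ \text{and their $z$-derivatives are }O(\eps^2\chi^2),\\
&\text{their $x$-derivatives, $u_3$ and $U\cdot\nabla U$ are }O(\eps^3\chi^2).
\end{aligned}
\end{equation}

\subsection{The Leray projection}
Let $\psi_j$ and $0=\nu_0<\nu_1<\cdots$ be the Neumann eigenfunctions and eigenvalues of $-m\pd_zm^{-1}\pd_z$ on $(0,1)$, orthonormal in $L^2(dz/m)$. Note that $\psi_0$ is a constant. For a vector field $g$, the field $g-m^{-1}\nabla_sp$ with $p=\sum p_j(x)\psi_j$ is solenoidal if and only if
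\begin{equation}
\label{eq:pj}
(\nu_j+s^2-\pd_x^2)p_j=\int_0^1(-\pd_xg_1\psi_j+sg_2\psi_j+g_3\psi_j')\,dz .
\end{equation}
We call $p$ the \emph{free pressure} of $g$. We denote $m^{-1}\nabla_sp$ by $\Gamma g$ when \eqref{eq:pj} is solved in $L^2$ with $s>0$, and by $\Gamma_ag$ when it is solved in $L^2_a$.

After conjugation by $e^{ax}$, the operator in \eqref{eq:pj} has the symbol $\nu_j+\tau$, where
$$\tau=(k+ia)^2+s^2=(k+ia+is)(k+ia-is).$$
In both cases (I) and (II) we have $|\nu_j+\tau|\gtrsim\nu_j+k^2+|s|^2+\eps^2$ for all $j\ge0$. By the Plancherel theorem and Bessel's inequality,
\begin{equation}
\label{eq:pbound}
\|\Gamma_ag\|+\|p-p_0\psi_0\|+\eps\|p_0\|\lesssim\|g\| .
\end{equation}

The Green functions of \eqref{eq:pj} in $L^2$ and in $L^2_a$ coincide, except when $j=0$ in case (I). There they are $e^{-s|x|}/(2s)$ and $1_{x<0}\sinh(sx)/s$, whose difference is $e^{-sx}/(2s)$. Let $\mG$ be the space of vector fields with the norm $\|g\|+\|\chi^{-1}(g_1,g_2)\|_{L^2}$. For $0<s\le\eps/8$ and $g\in\mG\cap L^2$, it follows that
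\begin{equation}
\label{eq:tail0}
\Gamma g=\Gamma_ag-s\ell_0(g)T,\qquad \ell_0(g)=\frac{\psi_0^2}{2}\int_\Omega e^{sx}(g_1+g_2)\,dxdz .
\end{equation}

Let $P$ and $P_a$ be the projections $g\mapsto g-M^{-1}\nabla_sp$ onto solenoidal fields in $L^2$ and in $L^2_a$. On pairs $(v,b)$ they act on $v$ only.

\begin{lemma}
\label{lem:Leray}
The operator $P_a$ is well defined and uniformly bounded. In case {\rm(II)}, $P=P_a$ on $L^2\cap L^2_a$. In case {\rm(I)}, there is a functional $\ell$ on $\mG$ such that $P_a$ and $\ell$ are analytic in $s$ and the following hold.
\begin{enumerate}
\item $|\ell(g)|\lesssim\eps^{-1}\|\chi^{-1}(g_1,g_2)\|_{L^2}+\eps\|g\|$.
\item Let $T_*=P_a(hT)$, so that $\|T_*\|\lesssim\eps^2$. For $0<s\le\eps/8$ and $g\in\mG\cap L^2$,
$$Pg=\widetilde Pg:=P_ag+s\ell(g)(T-T_*).$$
\item $\ell(g)=0$ if $g=M^{-1}\nabla_sp$ with $p$ localized. The same is true if $g$ is localized and solenoidal, provided that $s\ne0$ or $g_2=0$.
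\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=m^{-1}\nabla_sp$. Then $g-M^{-1}\nabla_sp=g+hq-q$ is solenoidal if and only if $q=\Gamma(g+hq)$ in $L^2$, or $q=\Gamma_a(g+hq)$ in $L^2_a$. Since $h=O(\eps^2)$, these equations are solved by Neumann series. This proves the assertions on $P_a$.

In case (I), consider for $q=q_a+\beta T\in L^2_a\oplus\C T$ the equation
\begin{equation}
\label{eq:q}
q=\Gamma_a(g+hq)-s\ell_0(g+hq)T .
\end{equation}
Multiplication by $h$ maps $L^2_a\oplus\C T$ into $\mG$ with norm $O(\eps^2)$, and $|\ell_0(g)|\lesssim\eps^{-1}\|\chi^{-1}(g_1,g_2)\|_{L^2}$. So \eqref{eq:q} is also solved by a Neumann series. We define $\ell(g)=\ell_0(g+hq)$, and (1) follows.

If $s>0$ and $g\in L^2$, then by \eqref{eq:tail0} this series agrees term by term with the one in $L^2$. Hence
$$Pg=\bigl\{g-s\ell(g)hT-(m/M)q_a\bigr\}+s\ell(g)T .$$
The field in braces is solenoidal, and $mq_a$ is a gradient in $L^2_a$. So this field is $P_a(g-s\ell(g)hT)$, which proves (2).

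If $g=M^{-1}\nabla_sp$, then $q=m^{-1}\nabla_sp$ satisfies $g+hq=q$, and $\ell_0(q)=0$ by integration by parts. Thus $q$ solves \eqref{eq:q} and $\ell(g)=0$. If $g$ is solenoidal, test the constraint with $e^{sx}$ when $s\ne0$, and with $x$ when $s=0$. This gives $\ell_0(g)=0$, so $q=0$ solves \eqref{eq:q}.
\end{proof}

\subsection{The groups}
We use the standard device of writing \eqref{eq:linear} as a bounded perturbation of transport. Let $[U,v]=U\cdot\nabla v-v\cdot\nabla U$ and $\mT f=(-[U,v],-U\cdot\nabla b)$. The operator $\mT$ generates the push-forward by the flow of $U$. This is a $C_0$ group on $L^2$ and on $L^2_a$. It is independent of $s$ and preserves solenoidal fields. The first equation of \eqref{eq:linear} reads
\begin{equation}
\label{eq:G}
\pd_tv+[U,v]+M^{-1}\nabla_sp=G(f):=-2v\cdot\nabla U+\frac{b}{M}\bigl(m'(\Theta)U\cdot\nabla U-N(\Theta)e_3\bigr).
\end{equation}
Hence $\mL(s)f=\mT f+(PG(f),v\cdot\nabla\Theta)$ generates a group on $\mX(s)$. Replacing $P$ by $P_a$ we obtain a generator $\mL_a(s)$ on $\mX_a(s)$. In case (II) we put $\tL=\mL_a$.

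In case (I) we define $\tL$ on $\mX_a(s)\oplus\C T$ by using $\widetilde P$ in place of $P$. This is legitimate because $G$ maps this space into $\mG$, and because $\mT T=-csT-[u,T]$ with $[u,T]\in\mX_a(s)$. Explicitly, for $f=f_a+\alpha T$,
\begin{equation}
\label{eq:block}
\tL f=\bigl\{\mL_af_a+\alpha F-s\pi(f)T_*\bigr\}+\bigl\{-cs\alpha+s\pi(f)\bigr\}T,
\end{equation}
where $\pi=\ell\circ G$ and $F=(P_aG(T)-[u,T],\,T\cdot\nabla\Theta)$. By \eqref{eq:size} and Lemma~\ref{lem:Leray},
\begin{equation}
\label{eq:coupling}
\|\pi\|\lesssim\eps,\qquad\|F\|\lesssim\eps^3,\qquad\|T_*\|\lesssim\eps^2 .
\end{equation}
For $s>0$, the groups $e^{t\mL(s)}$ and $e^{t\tL(s)}$ agree on $\mX(s)\cap\mY(s)$, since their Dyson series about $e^{t\mT}$ agree term by term. Also $\|e^{t\tL(s)}\|\le Ce^{Ct}$ for $t\ge0$, uniformly in $s$.

Finally, in case (I) the operator
$$R=R(\lambda,s)=(\lambda-\mL_a(s))^{-1}P_a\in B(L^2_a)$$
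is analytic in $(\lambda,s)$ wherever it exists and $\Re\lambda>-1$. Indeed, the formula for $\mL_a-n(1-P_a)$ defines an operator on all of $L^2_a$, which is a bounded perturbation of $\mT$ and is analytic in $s$. It equals $\mL_a$ on $\mX_a(s)$, and it acts as $\mT-n$ on the quotient by $\mX_a(s)$. For large $n$, the quotient has no spectrum in $\Re\lambda>-1$. So $R$ is the resolvent of this operator composed with $P_a$.

\section{Properties of the free operator and an energy estimate}
\label{sec:free}
The long wave of the first mode that moves to the right has the vertical profile $e=(c_0\phi',0,0,\phi)$. The coefficient of $f$ along $e$ is
$$A=\mA f:=\frac1{2c_0^2I}\int_0^1(c_0m\phi'v_1+N\phi b)\,dz .$$
The map $f\mapsto Ae$ is the orthogonal projection for the norm $\|f\|_0^2=\int e^{2ax}(m|v|^2+N|b|^2)$. Let $\omega$ be the Fourier multiplier $\min(1,|k|+|s|)$, acting on $e^{ax}A$, and put
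$$\mD(f)=\|f-Ae\|^2+\|\omega A\|^2 .$$
Then $\mD(f)$ controls $\|v_2\|^2$, $\|v_3\|^2$ and $\|\int_0^1v_1\,dz\|^2$.

The first lemma expresses the fact that the energy of free waves travels no faster than $c_0$.

\begin{lemma}
\label{lem:free}
Let $p^0$ be the free pressure of $-m^{-1}Nbe_3$ in $L^2_a$. Then
$$c_0\|f\|_0^2-2\Re\int e^{2ax}p^0\overline{v_1}\ge\gamma\mD(f)-C\eps^2\|f\|^2 .$$
\end{lemma}

\begin{proof}
The left-hand side is the integral against $e^{2ax}$ of
\begin{equation}
\label{eq:square}
c_0m\Bigl(|v_2|^2+|v_3|^2+\Bigl|v_1-\frac{p^0}{c_0m}\Bigr|^2\Bigr)+\frac1{c_0}\Bigl(c_0^2N|b|^2-\frac{|p^0|^2}{m}\Bigr).
\end{equation}
Let $p^h$ be the hydrostatic pressure, defined by $\pd_zp^h=-Nb$ and $\int_0^1p^h\,dz/m=0$. Let $\phi_n$ be the Dirichlet eigenfunctions of $(m\phi_n')'+c_n^{-2}N\phi_n=0$, with $c_0>c_1>\cdots$. They form an orthogonal basis of $L^2(Ndz)$. For $b=\phi_n$ we have $p^h=c_n^2m\phi_n'$, and these functions are orthogonal in $L^2(dz/m)$ with squared norms $c_n^2\int N\phi_n^2$. Write $b=\beta(x)\phi+b^\perp$ with $b^\perp\perp\phi$ in $L^2(Ndz)$. Then
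$$\int_0^1\frac{|p^h|^2}{m}\,dz\le c_0^2\int_0^1N|b|^2dz-\gamma\int_0^1|b^\perp|^2dz .$$

By \eqref{eq:pj}, $p^0_0=0$. For $j\ge1$, $p^0_j$ is obtained from $p^h_j$ by the multiplier $\vartheta_j=\nu_j/(\nu_j+\tau)$. Since $\Re\tau\ge k^2+|s|^2-C\eps^2$, we have
$$|\vartheta_j|^2\le1+C\eps^2-\gamma_j\omega^2\quad\text{with }\gamma_j>0,\qquad|\vartheta_j-1|\lesssim\omega+\eps .$$
Fix a $j\ge1$ for which the $j$th coefficient of $m\phi'$ is not zero. Then $\|\omega p_j^h\|^2\ge\gamma\|\omega\beta\|^2-C\|b^\perp\|^2$. Keeping only a small multiple of this gain, we find that the last bracket in \eqref{eq:square} contributes at least
$$\gamma\bigl(\|b^\perp\|^2+\|\omega\beta\|^2\bigr)-C\eps^2\|b\|^2 .$$
Moreover, $\|p^0/(c_0m)-c_0\beta\phi'\|\lesssim\|b^\perp\|+\|\omega\beta\|+\eps\|b\|$. Therefore \eqref{eq:square} controls $\|f-\beta e\|^2+\|\omega\beta\|^2$ up to $C\eps^2\|f\|^2$. Since $\|f-Ae\|+\|A-\beta\|\lesssim\|f-\beta e\|$, the lemma follows.
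\end{proof}

From now on, $\mX_a(s)$ carries the equivalent inner product $(\cdot,\cdot)$ given by $\int e^{2ax}(M|v|^2+N(\Theta)|b|^2)$.

\begin{lemma}
\label{lem:energy}
Assume {\rm(I)} or {\rm(II)}, and $|\Im s|\lesssim\eps^2$. Then for $f\in D(\mL_a)$,
$$\Re(\mL_af,f)\le-\gamma\eps\mD(f)+C\eps^3\|f\|^2 .$$
\end{lemma}

\begin{proof}
Define $p$ by $M^{-1}\nabla_sp=(1-P_a)G(f)$. The field $U$ is divergence free and tangent to the boundary, and $U\cdot\nabla\Theta=0$. Hence \eqref{eq:linear} gives
\begin{align*}
\Re(\mL_af,f)={}&a\int e^{2ax}U_1\bigl(M|v|^2+N(\Theta)|b|^2\bigr)+\Re\int e^{2ax}p\,\bigl(2a\overline{v_1}+(\bar s-s)\overline{v_2}\bigr)\\
&+\Re\int e^{2ax}\bigl\{-M(v\cdot\nabla U)\cdot\bar v+m'(\Theta)b(U\cdot\nabla U)\cdot\bar v-N(\Theta)(v\cdot\nabla\zeta)\bar b\bigr\}.
\end{align*}
The first term is at most $-ac_0\|f\|_0^2+C\eps^3\|f\|^2$. By \eqref{eq:size}, the last integral is $O(\eps^2\|v_3\|\|f\|+\eps^3\|f\|^2)$.

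By the proof of Lemma~\ref{lem:Leray}, $p-p^0$ is the free pressure of a field of norm $O(\eps^2\|f\|)$. By \eqref{eq:pbound}, it is the sum of a term of size $\eps^2\|f\|$ and a term of size $\eps\|f\|$ that is independent of $z$. The latter pairs only with $\int_0^1v_1\,dz$. Consequently,
$$\Re(\mL_af,f)\le-a\Bigl(c_0\|f\|_0^2-2\Re\int e^{2ax}p^0\overline{v_1}\Bigr)+C\eps^2\mD(f)^{1/2}\|f\|+C\eps^3\|f\|^2 .$$
Lemma~\ref{lem:free} and Young's inequality complete the proof.
\end{proof}

\section{Spectral stability in the KP-II scaling regime}
\label{sec:KP}
We introduce the scaled variables
$$X=\eps x,\qquad\lambda=d\eps^3\Lambda,\qquad s=\eps^2\sigma/\sqrt I .$$
In this section, $\sigma$ is either real and nonnegative, or complex with $|\sigma|\le1/8$.

\subsection{The linearized KP-II operator}
On $L^2_{1/4}(\R_X)$, let $\pd_X^{-1}=-\int_X^\infty$ and
$$L^0_\sigma=\pd_X-\pd_X^3+\sigma^2\pd_X^{-1},\qquad L_\sigma=L^0_\sigma-6\pd_X(Q\,\cdot).$$
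The symbol of $L_\sigma^0$ is $\mu-\mu^3+\sigma^2/\mu$ with $\mu=ik-\frac14$. Its real part is at most $-\frac{11}{64}-\frac34k^2$. So for $\Re\Lambda\ge-1/8$, the operator $\Lambda-L^0_\sigma$ is invertible and $(\Lambda-L^0_\sigma)^{-1}\pd_XQ$ is compact.

The next lemma is known for real $\sigma$ \cite{APS,Miz,PW}. We recall the computation because we also need complex $\sigma$.

\begin{lemma}
\label{lem:KP}
The spectrum of $L_\sigma$ in $\Re\Lambda\ge-1/8$ is contained in the set of the two numbers
$$\Lambda^{KP}_\pm(\sigma)=\pm\frac{2i\sigma}{\sqrt3}\sqrt{1\pm\frac{4i\sigma}{\sqrt3}}=\pm\frac{2i\sigma}{\sqrt3}-\frac43\sigma^2+O(\sigma^3).$$
The eigenvalue $0$ of $L_\sigma|_{\sigma=0}$ has algebraic multiplicity two. For each $\sigma_1>0$ we have $\sup_{\sigma\ge\sigma_1}\Re\Lambda^{KP}_\pm(\sigma)<0$.
\end{lemma}

\begin{proof}
In this half plane the spectrum consists of eigenvalues. If $L_\sigma A=\Lambda A$, then $Y=\pd_X^{-2}A$ solves
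$$Y''''-Y''+6QY''+\Lambda Y'-\sigma^2Y=0 .$$
The polynomial $\mu^4-\mu^2+\Lambda\mu-\sigma^2$ has no root on the line $\Re\mu=-1/4$. Deforming to $\sigma=0$ and $\Lambda\to+\infty$, we see that exactly one root $\mu$ lies to the left of this line. Hence $Y$ is a multiple of the explicit solution
$$e^{\mu X}\bigl(6\mu^2\tanh(X/2)-4\mu^3-2\mu-\Lambda\bigr).$$
This function belongs to $L^2_{1/4}$ near $-\infty$ only if $\Lambda=-2\mu(\mu+1)(2\mu+1)$. In that case $\sigma^2=-3\mu^2(\mu+1)^2$, so that $\mu(\mu+1)=\pm i\sigma/\sqrt3$. The condition $\Re\mu<-1/4$ selects $2\mu+1=-\sqrt{1\pm4i\sigma/\sqrt3}$. This gives the formula for $\Lambda^{KP}_\pm$, and the last assertion follows from it.

For $\sigma=0$, the kernel is spanned by $Q'$, and $Q_1=Q+XQ'/2$ is mapped to $-Q'$. The range is annihilated by $Q$, whereas $\int QQ_1=\frac34\int Q^2\ne0$. So the multiplicity is two.
\end{proof}

\subsection{Resolvent estimates}
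In this subsection we suppose that
\begin{equation}
\label{eq:res}
(\lambda-\mL_a)f=d\eps^3g,\qquad\|f\|\le1,\quad\|g\|\le1,\quad\Re\Lambda\ge-1 .
\end{equation}
Lemma~\ref{lem:energy} gives $\mD(f)\lesssim\eps^2$. Let $S_K$ be the restriction of $e^{ax}A$ to the frequencies $|k|\le K\eps$. For $K\le\eps^{-1}$ we obtain
\begin{equation}
\label{eq:conc}
\|f-Ae\|\lesssim\eps,\qquad\|(1-S_K)A\|\lesssim K^{-1},\qquad\min(1,|s|)\|A\|\lesssim\eps .
\end{equation}

Put $\fd=\lambda-c\pd_x$ and $g=(g_v,g_b)$. We write \eqref{eq:res} as
$$m\fd v+\nabla_sp+Nbe_3=\mathsf{R},\qquad\fd b-v_3=\mathsf{R}_4,$$
where
\begin{align*}
\mathsf{R}&=-(M-m)\fd v-M(u\cdot\nabla v+v\cdot\nabla u)+m'(\Theta)b\,U\cdot\nabla U-(N(\Theta)-N)be_3+d\eps^3Mg_v,\\
\mathsf{R}_4&=-u\cdot\nabla b-v\cdot\nabla\zeta+d\eps^3g_b .
\end{align*}
Define the following functions of $x$:
$$V_i=\int_0^1m\phi'v_i\,dz\quad(i=1,2),\qquad W=\int_0^1m\phi v_3\,dz,\qquad B=\int_0^1N\phi b\,dz .$$
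Test the three momentum equations with $\phi'$, $\phi'$ and $\phi$, and eliminate $\int_0^1p\phi'\,dz$. Test the equation for $b$ with $N\phi=-c_0^2(m\phi')'$, and use the constraint. In the sense of distributions we obtain
\begin{align}
\notag \fd(V_1+\pd_xW)+\pd_xB&=r_1:=\textstyle\int_0^1(\phi'\mathsf{R}_1+\phi\,\pd_x\mathsf{R}_3)\,dz,\\
\label{eq:V2} \fd(V_2+sW)+sB&=r_2:=\textstyle\int_0^1(\phi'\mathsf{R}_2+s\phi\mathsf{R}_3)\,dz,\\
\notag \fd B+c_0^2(\pd_xV_1-sV_2)&=r_3:=\textstyle\int_0^1N\phi\mathsf{R}_4\,dz .
\end{align}
Since $c_0V_1+B=2c_0^2IA$, the first and third equations give
\begin{equation}
\label{eq:A}
2c_0^2I\bigl(\lambda-(c-c_0)\pd_x\bigr)A+c_0\fd\pd_xW-c_0^2sV_2=c_0r_1+r_3 .
\end{equation}

In the $r_i$ we remove $z$-derivatives from $f$ by integration by parts, using $u_3|_{z=0,1}=0$. We put $x$-derivatives in divergence form, and note that $S_K\pd_x=O_K(\eps)$. Suppose $|s|\lesssim\eps$. By \eqref{eq:size}, every term is then $O_K(\eps^3+\eps^2|\lambda|)$ after applying $S_K$, except those containing $v_3\pd_zu_1$ or $v_3\zeta_z$. These are $O(\eps^3)$ as well, because $\|v_3\|\lesssim\eps$ by \eqref{eq:conc}. Thus
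\begin{equation}
\label{eq:rough}
\|S_Kr_i\|\le C_K(\eps^3+\eps^2|\lambda|),\qquad\|V_2\|+\|W\|+\|B-c_0^2IA\|\lesssim\eps .
\end{equation}

\begin{lemma}
\label{lem:large}
There is $K_0$ such that, for small $\eps$, if $\Re\Lambda\ge-1$ and $|\Lambda|+|\sigma|\ge K_0$, then $d\eps^3\|f\|\le\|(\lambda-\mL_a)f\|$ for all $f\in D(\mL_a)$.
\end{lemma}

\begin{proof}
Otherwise \eqref{eq:res} has a solution with $\|f\|=1$. By \eqref{eq:conc}, $|s|\lesssim\eps$, and we can fix $K$ independent of $\eps$ so that $\|S_KA\|\gtrsim1$. Apply $S_K$ to \eqref{eq:A} and \eqref{eq:V2}, and use \eqref{eq:rough}. We find
$$|\lambda|\lesssim\eps^3+\eps^2|\lambda|+\eps|s|,\qquad|s|\lesssim\eps^2+\eps|\lambda| .$$
Hence $|\lambda|\lesssim\eps^3$ and $|s|\lesssim\eps^2$. This is a contradiction if $K_0$ is large.
\end{proof}

\begin{proposition}
\label{prop:approx}
Let $(\Lambda,\sigma)$ range over a compact set on which $\Re\Lambda\ge-1/8$ and $\Lambda\ne\Lambda^{KP}_\pm(\sigma)$. Then for small $\eps$, every solution of $(\lambda-\mL_a)f=d\eps^3g$ satisfies $\|f\|\lesssim\|g\|$. Moreover,
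$$\bigl\|f-\bigl((\Lambda-L_\sigma)^{-1}\mA g\bigr)e\bigr\|=o(1)\|g\|\quad\text{uniformly as }\eps\to0 .$$
\end{proposition}

\begin{proof}
Normalize $f$ and $g$ as in \eqref{eq:res}. The constraint gives
\begin{equation}
\label{eq:v3}
v_3=-\int_0^z(\pd_xv_1-sv_2)\,dz .
\end{equation}
By \eqref{eq:v3}, \eqref{eq:conc}, \eqref{eq:V2} and \eqref{eq:rough},
$$S_KW=-c_0\eps\,\pd_XS_KA+O_K(\eps^2),\qquad S_KV_2=\frac{c_0Is}{\eps}\,\pd_X^{-1}S_KA+O_K(\eps^2).$$
So $S_K$ applied to the left-hand side of \eqref{eq:A} equals
$$2c_0^2Id\eps^3\bigl\{S_K(\Lambda-L_\sigma^0)A+O_K(\eps)\bigr\}.$$

On the right-hand side of \eqref{eq:A}, eliminate $v_3$ by \eqref{eq:v3} and again put $x$-derivatives in divergence form. Each term now carries a factor $\eps^3$. We may therefore replace $f$ by $Ae$ and $Z$ by $2\kappa^{-1}Q\phi$, with an error $O_K(\eps^4)$. The terms of order $\eps^3$ that involve the wave are linear in $Q$ and contain exactly one $X$-derivative. Hence there are constants $\kappa_1$ and $\kappa_2$, depending only on $m$ and $N$, such that
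\begin{equation}
\label{eq:reduced}
S_K\bigl\{(\Lambda-L^0_\sigma)A-\kappa_1\pd_X(QA)-\kappa_2Q'A-\mA g\bigr\}=O_K(\eps).
\end{equation}

To identify the constants, apply \eqref{eq:reduced} with $\Lambda=\sigma=0$ and $g=0$ to the translation mode. It satisfies $\mL_a(0)f_0=0$ and $f_0=2\kappa^{-1}\eps^3(Q'e+O(\eps))$. Letting $\eps\to0$ and using $Q-Q''=3Q^2$, we get
$$(6+\kappa_1)(QQ')'+\kappa_2Q'^2=0 .$$
Integration over $\R$ shows that $\kappa_2=0$, and then $\kappa_1=-6$.

Now apply $(\Lambda-L_\sigma^0)^{-1}$ to \eqref{eq:reduced}. For the frequencies removed by $S_K$, use \eqref{eq:conc} and the bound $(1-S_K)(\Lambda-L^0_\sigma)^{-1}\pd_X=O(K^{-1})$. This yields
$$\bigl\|A+6(\Lambda-L^0_\sigma)^{-1}\pd_X(QA)-(\Lambda-L_\sigma^0)^{-1}\mA g\bigr\|\le CK^{-1}+C_K\eps .$$
By Lemma~\ref{lem:KP}, the operator $1+6(\Lambda-L^0_\sigma)^{-1}\pd_XQ$ has a uniformly bounded inverse on the given compact set. Let $\eps\to0$ and then $K\to\infty$. Together with \eqref{eq:conc}, this proves the approximation with the error $o(1)(\|f\|+\|g\|)$. Both assertions follow.
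\end{proof}

Put $r=1/16$. Fix $\sigma_0\in(0,1/8]$ so that $|\Lambda^{KP}_\pm(\sigma)|\le r/2$ for complex $|\sigma|\le\sigma_0$. A connected set of $\lambda$ on which $\lambda-\mL_a$ is uniformly bounded below lies in the resolvent set as soon as it contains large real $\lambda$. So Lemma~\ref{lem:large} and Proposition~\ref{prop:approx} show, for small $\eps$, that $R$ exists and
\begin{equation}
\label{eq:R}
\|R\|\lesssim\eps^{-3}\quad\text{if}\quad
\begin{cases}
|\sigma|\le\sigma_0,\ \Re\Lambda\ge-2r,\ |\Lambda|\ge r,\quad\text{or}\\
\sigma\ge\sigma_1,\ \Re\Lambda\ge-\beta_1 .
\end{cases}
\end{equation}
Here $\sigma_1>0$ is any number independent of $\eps$, and $\beta_1>0$ depends on $\sigma_1$. The second line includes case (II).

\section{Resonant modes of the linearized operator}
\label{sec:resonant}
In this section we are in case (I), and $|\sigma|\le\sigma_0$.

\subsection{The two modes of $\mL_a$}
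Let $\Pi=\Pi(s)=(2\pi i)^{-1}\oint R\,d\lambda$, the integral being taken over $|\Lambda|=r$. This is a projection on $L^2_a$, and it is analytic in $s$.

We have $\mL_a(0)f_0=0$. Differentiating the steady equations along $\mathsf{C}=c+\delta$ shows that $-f_1-(e_1,0)$ is a steady solution of \eqref{eq:linear} with the localized pressure $\pd_\delta\mathsf{P}$. It follows that $\mL_a(0)f_1=f_0$. Thus $\Pi(0)$ has rank at least two. By Proposition~\ref{prop:approx} and Lemma~\ref{lem:KP}, its restriction to $\mX_a(0)$ is at distance $o(1)$ from an operator of rank at most two. So the range of $\Pi(0)$ is $\operatorname{span}\{f_0,f_1\}$, and $\Pi(s)$ has rank two for all $|\sigma|\le\sigma_0$.

Let $D(\Lambda,\sigma)$ be the characteristic polynomial of $(d\eps^3)^{-1}\mL_a$ on the range of $\Pi$. We denote its roots by $\Lambda^a_\pm$ and put $\lambda_\pm^a=d\eps^3\Lambda_\pm^a$.

\begin{lemma}
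\label{lem:D}
We have $D=\Lambda^2+\sigma^2(d_1(\sigma)\Lambda+d_0(\sigma))$, where $d_0$ and $d_1$ are even and analytic, and $d_0(0)\to4/3$ and $d_1(0)\to8/3$ as $\eps\to0$. There is $\sigma_1\in(0,\sigma_0/2)$, independent of $\eps$, such that for small $\eps$ and $0<\sigma\le\sigma_1$,
$$\Lambda^a_-=\overline{\Lambda^a_+},\qquad\Re\Lambda_+^a\le-\sigma^2,\qquad\sigma\le\Im\Lambda_+^a\le|\Lambda_+^a|\le2\sigma .$$
\end{lemma}

\begin{proof}
The change $v_2\mapsto-v_2$ conjugates $\mL_a(s)$ to $\mL_a(-s)$, so $D$ is even in $\sigma$. Also $D(\Lambda,0)=\Lambda^2$. This gives the form of $D$. Its coefficients are bounded uniformly in $\eps$, since $|\Lambda^a_\pm|<r$.

For real $\sigma>0$ the operator $\mL_a$ is real. By Proposition~\ref{prop:approx}, both roots approach the non-real pair $\Lambda^{KP}_\pm(\sigma)$ as $\eps\to0$. By conjugation symmetry, one root tends to each member of the pair. Vitali's theorem now shows that
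$$d_0\to\sigma^{-2}\Lambda^{KP}_+\Lambda^{KP}_-,\qquad d_1\to-\sigma^{-2}(\Lambda^{KP}_++\Lambda^{KP}_-)$$
uniformly for complex $|\sigma|\le\sigma_0/2$. The remaining assertions follow from the quadratic formula.
\end{proof}

We fix this $\sigma_1$, taking it so small that $\sigma_1^2\le r$. By Lemma~\ref{lem:D}, $\lambda^a_\pm=\pm i\lambda_1s+O(s^2)$, where $\lambda_1=d\eps\sqrt{Id_0(0)}$. The Cayley--Hamilton theorem gives
\begin{equation}
\label{eq:CH}
R=\frac{(\mL_a+\lambda-\lambda_+^a-\lambda_-^a)\Pi}{(\lambda-\lambda_+^a)(\lambda-\lambda_-^a)}+R(1-\Pi),
\end{equation}
and the last term is analytic in $|\Lambda|\le2r$.

\begin{lemma}
\label{lem:J}
We have $\mE(f_1)\ne0$, and $\mL_a(0)\Pi(0)g=J(g)f_0$ for $g\in L^2_a$.
\end{lemma}

\begin{proof}
Let $s=0$ and $Y=N(\Theta)\zeta-\frac12m'(\Theta)|u|^2$. Test \eqref{eq:linear} with $(u,Y)$. Since $U\cdot\nabla\zeta=u_3$, the terms containing $b$ cancel, and we obtain
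$$\mE(\mL_af)=\int_\Omega v\cdot\Bigl\{MU\cdot\nabla U+N(\Theta)\zeta\nabla\Theta-\frac12\nabla(M|u|^2)\Bigr\}.$$
By \eqref{eq:DJL}, the field in braces is the gradient of the localized function $\frac12M(c^2|\nabla\Theta|^2-c^2-|u|^2)$. Hence $\mE$ vanishes on the range of $\mL_a(0)$. This range contains $f_0$ and $(1-\Pi(0))\mX_a(0)$. Also $\mE\circ P_a=\mE$, because $u$ is localized and solenoidal. Since $\mE\ne0$, we conclude that $\mE(f_1)\ne0$ and that $J(g)$ is the coefficient of $f_1$ in $\Pi(0)g$.
\end{proof}

\subsection{Coupling with the potential flow}
The following exact cancellations are the main point of the proof.

\begin{lemma}
\label{lem:cancel}
Fix $\eps$ and let $s\downarrow0$.
\begin{enumerate}
\item $\pi\Pi=O(s)$.
\item If $\mathsf{y}$ is an eigenvector of $\mL_a(s)$ for $\lambda_\pm^a$, then $|\pi(\mathsf{y})|\lesssim s^2\|\mathsf{y}\|$.
\item At $s=0$ there is $f_2\in D(\mL_a)$ with $\mL_af_2=-F$ and $\pi(T+f_2)=0$. In particular, $\mL_a\Pi F=O(s)$.
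\end{enumerate}
\end{lemma}

\begin{proof}
(1) At $s=0$, formula \eqref{eq:G} shows that $G(f_0)$ and $G(f_1)$ are sums of two terms. One is a localized solenoidal field with zero second component. The other is $M^{-1}\nabla_0p$ with $p$ localized. By Lemma~\ref{lem:Leray}(3), $\pi(f_0)=\pi(f_1)=0$. So $\pi\Pi$ vanishes at $s=0$, and (1) follows by analyticity.

(2) Let $\lambda=\lambda^a_\pm$. A slowly bent solitary wave is described by
$$f^\sharp=f_0+\lambda f_1+s(0,u_1,0,0)+s^2(0,0,c\zeta,0),\qquad p^\sharp=\pd_x\mathsf{P}-\lambda\pd_\delta\mathsf{P}.$$
Both are localized, and the velocity of $f^\sharp$ is solenoidal because $u_1=c\zeta_z$. We claim that $e^{\lambda t}(f^\sharp,p^\sharp)$ solves \eqref{eq:linear} up to a localized error $O(s^2)$. For $v_1$, $v_3$ and $b$ this follows from the equations satisfied by $f_0$ and $f_1$. In the equation for $v_2$, the term of order $s$ is $s(MU\cdot\nabla u_1+\pd_x\mathsf{P})$, which vanishes by the steady Euler equations. This proves the claim. By \eqref{eq:G} and Lemma~\ref{lem:Leray}(3), it follows that
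$$(\lambda-\mL_a)f^\sharp=O(s^2),\qquad\pi(f^\sharp)=O(s^2).$$
Hence $(1-\Pi)f^\sharp=O(s^2)$ and $\pi(\Pi f^\sharp)=O(s^2)$. The eigenspace of $\lambda^a_\pm$ is spanned by
$$\mathsf{y}=(\mL_a-\lambda^a_\mp)\Pi f^\sharp=(\lambda^a_\pm-\lambda^a_\mp)\Pi f^\sharp+\Pi\,O(s^2).$$
We have $\|\mathsf{y}\|\gtrsim s$, and $\pi(\mathsf{y})=O(s^3)$ by (1). This proves (2).

(3) Apply Proposition~\ref{prop:wave} with $\mathsf{C}=c-\delta/m$, and differentiate in $\delta$. We obtain a steady solution of \eqref{eq:linear} that is independent of $y$, has localized pressure, and differs from $(e_1/m,0)$ by a localized function. Add the transverse velocity $v_2=-1/M$, which is also steady. The result has the form $T+f_2$ with $f_2$ localized and solenoidal. By \eqref{eq:G},
$$G(T+f_2)=[U,v]+M^{-1}\nabla_0p,$$
where $v$ is the velocity of $T+f_2$. The field $[U,v]$ is localized and solenoidal, and its second component is zero. Hence $\pi(T+f_2)=0$ and $\mL_af_2+F=0$. Finally, $\mL_a\Pi F=-\mL_a^2\Pi f_2=0$ at $s=0$.
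\end{proof}

We now solve $(\lambda-\tL)(f_a+\alpha T)=g_a+g_TT$. Put
$$k=R\bigl(F-(\lambda+cs)T_*\bigr),\qquad\Delta=\lambda+cs-s\pi(T+k),\qquad g'=g_a+g_TT_* .$$
If $R$ exists and $\Delta\ne0$, then by \eqref{eq:block} the unique solution is
\begin{equation}
\label{eq:solve}
\alpha=\Delta^{-1}\bigl(g_T+s\pi(Rg')\bigr),\qquad f_a=\alpha k+Rg' .
\end{equation}
These formulas hold throughout case (I). Wherever \eqref{eq:R} holds, \eqref{eq:coupling} gives
\begin{equation}
\label{eq:Delta1}
|\pi(T+k)|\lesssim\eps+|\lambda+cs| .
\end{equation}
The next lemma treats the disc $|\Lambda|\le r$.

\begin{lemma}
\label{lem:Delta}
For $|\Lambda|\le r$ and $|\sigma|\le\sigma_0/2$,
$$\pi(T+k)=q(\Lambda,\sigma)+\frac{n_1(\sigma)\Lambda+n_0(\sigma)}{D(\Lambda,\sigma)},$$
where $q$, $n_0$ and $n_1$ are analytic, $q(0,0)=0$, and uniformly in $\eps$,
$$|q|\lesssim\eps,\qquad|n_1|\lesssim\eps|\sigma|^2,\qquad|n_0|\lesssim\eps|\sigma|^3 .$$
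\end{lemma}

\begin{proof}
By \eqref{eq:CH}, the function $\Phi=D\,\pi(T+k)$ is analytic for $|\Lambda|\le2r$ and $|\sigma|\le\sigma_0$. By \eqref{eq:Delta1} and the maximum principle, $|\Phi|\lesssim\eps$ there. Define $q$ as the Cauchy integral of $\Phi/D$ over $|\Lambda|=2r$. Then $\Phi=qD+n_1\Lambda+n_0$, and $q$, $n_1$ and $n_0$ are $O(\eps)$.

Now fix $\eps$ and let $s\downarrow0$. By \eqref{eq:CH}, $\Phi(\Lambda_\pm^a,\sigma)$ is a fixed multiple of $\pi(\mathsf{y}_\pm)$, where
$$\mathsf{y}_\pm=(\mL_a-\lambda^a_\mp)\Pi\bigl(F-(\lambda^a_\pm+cs)T_*\bigr).$$
This vector lies in the eigenspace of $\lambda^a_\pm$, and it is $O(s)$ by Lemma~\ref{lem:cancel}(3). Lemma~\ref{lem:cancel}(2) therefore gives $n_1\Lambda^a_\pm+n_0=O(\sigma^3)$. Since $|\Lambda_+^a-\Lambda_-^a|\ge2\sigma$, the functions $n_1$ and $n_0$ vanish at $\sigma=0$ to orders at least $2$ and $3$. These orders of vanishing hold for every small $\eps$, so the Schwarz lemma gives the uniform bounds.

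At $s=0$ we have $k=f_2-\lambda R(f_2+T_*)$. By Lemma~\ref{lem:cancel}(1) and (3),
$$q(\Lambda,0)=\pi(T+k)=-\lambda\,\pi\bigl(R(1-\Pi)(f_2+T_*)\bigr).$$
This vanishes at $\lambda=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:modes}}
\label{sec:proof1}
We use the Gearhart--Pr\"uss theorem \cite{Pr} in the following form. Suppose that a semigroup on a Hilbert space satisfies $\|e^{tL}\|\le C_1e^{C_1t}$, and that $\|(\lambda-L)^{-1}\|\le C_2$ for $\Re\lambda\ge-\gamma$. Then $\|e^{tL}\|\le Ce^{-\gamma t}$. The constant $C$ depends only on $C_1$, $C_2$ and $\gamma$, as one sees by applying the theorem to orthogonal sums.

First we show that for small $\eps$ and $0<s\le\eps/8$, the operator $R$ exists and
\begin{equation}
\label{eq:Delta2}
|\Delta|\ge\tfrac12|\lambda+cs|\ge\tfrac14cs\quad\text{if}\quad
\begin{cases}\sigma\ge\sigma_1,\ \Re\Lambda\ge-\beta_1,\quad\text{or}\\ \sigma\le\sigma_1,\ \Re\Lambda\ge-\sigma^2/2 .\end{cases}
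\end{equation}
In both regions $\Re\lambda\ge-cs/2$, so $|\lambda+cs|\ge cs/2$. Where \eqref{eq:R} applies, \eqref{eq:Delta2} follows from \eqref{eq:Delta1}.

It remains to consider $\sigma\le\sigma_1$ and $|\Lambda|\le r$. By Lemma~\ref{lem:D}, $\Lambda$ is at distance at least $\sigma^2/2$ from both roots of $D$. Its distance from the root in the opposite (upper or lower) half plane is at least $\max(\sigma,|\Lambda|-2\sigma)$. Hence
$$|D|\gtrsim\sigma^2(|\Lambda|+\sigma).$$
Lemma~\ref{lem:Delta} then gives $|\pi(T+k)|\lesssim\eps$, and \eqref{eq:Delta2} follows.

From now on $\eps$ is fixed. Let $s_0>0$ be arbitrary. By \eqref{eq:R}, \eqref{eq:CH}, \eqref{eq:solve} and \eqref{eq:Delta2}, the resolvent of $\tL(s)$ is bounded in a half plane $\Re\lambda\ge-\gamma$, uniformly in $s\ge s_0$. Here the growth $\|k\|\lesssim1+|\lambda+cs|$ is compensated by the factor $\Delta^{-1}$. This proves (1).

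Let $s_0$ be small and $s\le s_0$. On the set $\Re\Lambda\ge-2r$, $|\Lambda|\ge r$ we have $|\lambda+cs|\gtrsim1$. By \eqref{eq:R}, \eqref{eq:solve} and \eqref{eq:Delta1}, the resolvent of $\tL(s)$ is uniformly bounded there. Let $\widetilde\Pi(s)$ be the spectral projection for the disc $|\Lambda|<r$. By the maximum principle, $(\lambda-\tL)^{-1}(1-\widetilde\Pi)$ is uniformly bounded in $\Re\Lambda\ge-2r$. This gives the decay estimate in (2).

By \eqref{eq:block}, $\tL$ is a perturbation of $\mL_a\oplus(-cs)$ of rank at most two, built from the functionals $\alpha$ and $\pi$. Its perturbation determinant is
$$1+s\pi(RT_*)-\frac{s\pi(T+RF)}{\lambda+cs}=\frac{\Delta}{\lambda+cs}.$$
By the Weinstein--Aronszajn formula \cite[Chapter IV, \S6]{Kato}, the order of this determinant at a point is the change in the algebraic multiplicity of the eigenvalue there. So the eigenvalues of $\tL$ in the disc are, with multiplicity, the zeros of
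\begin{equation}
\label{eq:char}
D\Delta=(\lambda+cs-sq)D-s(n_1\Lambda+n_0).
\end{equation}
For $s=0$ this function is $\lambda\Lambda^2$, so it has three zeros for small $s$. By Lemmas~\ref{lem:D} and \ref{lem:Delta}, the lowest homogeneous part of its Taylor series in $(\lambda,s)$ is a nonzero multiple of
$$(\lambda+cs)(\lambda^2+\lambda_1^2s^2).$$
The three slopes $-c$ and $\pm i\lambda_1$ are distinct. Setting $\lambda=s\lambda'$ and applying the implicit function theorem, we obtain three simple zeros $\lambda_3$ and $\lambda_\pm$ that are analytic in $s$. For real $s$ we have $\lambda_-=\overline{\lambda_+}$, since the operator is real. By \eqref{eq:Delta2}, the three real parts are at most $-\gamma s^2$.

Finally, \eqref{eq:char} and Lemma~\ref{lem:Delta} show that $D=O(\eps\sigma^3)$ at $\lambda=\lambda_+$ as $\sigma\to0$, with a constant independent of $\eps$. Hence $(d\eps^3)^{-1}\lambda_+=\Lambda_+^a+O(\eps\sigma^2)$. Therefore
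$$\lambda_1=d\eps\sqrt{Id_0(0)},\qquad\lambda_2=\frac{dI}{\eps}\Bigl(\frac{d_1(0)}2+O(\eps)\Bigr).$$
Since $dI=c_0/2$, Lemma~\ref{lem:D} gives the stated asymptotics. \qed

\section{Proof of Theorems~\ref{thm:dynamics} and \ref{thm:spectrum}}
\label{sec:proof2}
Here $\eps$ is fixed. Both theorems follow from one estimate.

\begin{lemma}
\label{lem:local}
Let $s>0$ and $\chi^{-1}g\in L^2(\Omega)$. Then for $t\ge0$,
$$\bigl\|\chi\bigl(e^{t\mL(s)}Pg-w_t(s)J(g)f_0\bigr)\bigr\|_{L^2}\le Ce^{-\gamma\min(s^2,1)t}\|\chi^{-1}g\|_{L^2}.$$
\end{lemma}

\begin{proof}
Let $\|\chi^{-1}g\|_{L^2}=1$. By Lemma~\ref{lem:Leray}, $Pg$ is bounded in $\mY(s)$, and $e^{t\mL}Pg=e^{t\tL}Pg$. Also $\|\chi f\|_{L^2}\lesssim\|f\|_{\mY(s)}$. For $s\ge s_0$, both terms on the left decay exponentially, by Theorem~\ref{thm:modes}(1) and $\Re\lambda_2>0$.

Let $s\le s_0$. Consider the three circles of radius $\delta s$ about $\pm i\lambda_1s$ and $-cs$, where $\delta$ is small and fixed. After decreasing $s_0$, each circle encloses exactly one eigenvalue of $\tL$. On these circles $|D|\asymp s^2$ and $|\Delta|\asymp s$. By \eqref{eq:CH} and Lemma~\ref{lem:cancel}(3), $k=O(s^{-1})$ there. The range of $(\mL_a-\lambda_-^a)\Pi$ is an eigenspace, so Lemma~\ref{lem:cancel}(1) and (2) give $\pi R=O(1)$.

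For the datum $Pg$, Lemma~\ref{lem:Leray}(2) gives $g_T=s\ell(g)$ and $g'=P_ag$ in \eqref{eq:solve}. Hence $\alpha=O(1)$, and
$$(\lambda-\tL)^{-1}Pg=Rg+O(s^{-1})$$
on the three circles. We integrate over them and use \eqref{eq:CH} and Lemma~\ref{lem:J}. The eigenprojections $\widetilde\Pi_\pm$ and $\widetilde\Pi_3$ of $\tL$ satisfy
$$\widetilde\Pi_\pm Pg=\frac{(\mL_a-\lambda^a_\mp)\Pi g}{\lambda^a_\pm-\lambda^a_\mp}+O(1)=\pm\frac{J(g)f_0}{2i\lambda_1s}+O(1),\qquad\widetilde\Pi_3Pg=O(1).$$
By Theorem~\ref{thm:modes}(2),
$$e^{t\tL}Pg=\frac{e^{t\lambda_+}-e^{t\lambda_-}}{2i\lambda_1s}J(g)f_0+O(e^{-\gamma s^2t}).$$
The quotient differs from $w_t(s)$ by $O(ts^2e^{-\gamma s^2t})$. Decreasing $\gamma$, we obtain the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamics}]
Estimate \eqref{eq:fibre} is Lemma~\ref{lem:local} with $g=\hat f(0,\eta)$. Integrate it in $\eta$ and apply the Cauchy--Schwarz inequality. Since
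$$\int_\R e^{-2\gamma\min(\eta^2,1)t}(1+\eta^2)^{-1}\,d\eta=O(t^{-1/2}),$$
we obtain \eqref{eq:asymp}.

For the last assertion, write $\lambda_2=\lambda'+i\lambda''$ with $\lambda'>0$. Then
$$w_t(\eta)=\frac{\sin\lambda_1\eta t}{\lambda_1\eta}\,e^{-\lambda'\eta^2t}\cos(\lambda''\eta^2t)-\cos(\lambda_1\eta t)\,e^{-\lambda'\eta^2t}\,\frac{\sin(\lambda''\eta^2t)}{\lambda_1|\eta|}.$$
The kernel of the first term is the convolution of $(2\lambda_1)^{-1}1_{|y|\le\lambda_1t}$ with $t^{-1/2}\Psi_1(y/\sqrt t)$, where $\Psi_1$ is a Schwartz function of integral $1$. The kernel of the second term is $\sum_\pm\Psi_2((y\pm\lambda_1t)/\sqrt t)$, where $\Psi_2$ has an integrable Fourier transform and so vanishes at infinity. Thus the kernel of $w_t(D_y)$ is uniformly bounded and tends to $(2\lambda_1)^{-1}$ locally uniformly. The dominated convergence theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
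Give $\mX(s)$ the norm defined by $\int(M|v|^2+N(\Theta)|b|^2)$, and put
$$\mathcal{B}f=P\bigl(-v\cdot\nabla U+M^{-1}m'(\Theta)b\,U\cdot\nabla U,\ -v\cdot\nabla\zeta\bigr).$$
The energy identity in the proof of Lemma~\ref{lem:energy}, with $a=0$, shows that $\mL(s)-\mathcal{B}$ generates a unitary group $S(t)$. By \eqref{eq:size}, $\mathcal{B}=P\chi\mathsf{E}\chi$ for a bounded matrix function $\mathsf{E}$. Applying Duhamel's formula twice, we get
\begin{align*}
e^{t\mL(s)}=S(t)&+\int_0^tS(t-t_1)\mathcal{B}S(t_1)\,dt_1\\
&+\int_0^t\!\!\int_0^{t_1}S(t-t_1)\mathcal{B}e^{(t_1-t_2)\mL(s)}\mathcal{B}S(t_2)\,dt_2\,dt_1 .
\end{align*}
Since $|w_t(s)|\lesssim1+t$, Lemma~\ref{lem:local} gives $\|\chi e^{t\mL(s)}P\chi\|_{B(L^2)}\lesssim1+t$. Hence $\|e^{t\mL(s)}\|\lesssim(1+t)^3$ uniformly in $s>0$. The Plancherel theorem in $y$ gives the bound on $\mX$ for $t\ge0$.

Because $\zeta$ is even, \eqref{eq:linear} is invariant under $(t,x,v_2,v_3)\mapsto(-t,-x,-v_2,-v_3)$. So the bound holds for $t\le0$ as well. The Laplace transform of the group then provides the resolvent for every $\lambda$ with $\Re\lambda\ne0$.
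\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:wave}}
\label{sec:app}
We use the long-wave fixed point argument in the form given by Friesecke and Pego \cite{FP}. Extend $m$ and $N$ smoothly beyond $[0,1]$. Let
$$H_c=-m^{-1}(\pd_zm\pd_z+c^{-2}N)$$
with Dirichlet conditions in $L^2(m\,dz)$. Its lowest eigenvalue vanishes at $c=c_0$, and its derivative with respect to $c$ there is $2I/c_0=1/d$. We define $c=c_0+d\eps^2+O(\eps^4)$ by requiring this eigenvalue to equal $\eps^2$.

For $\mathsf{C}\equiv c$, equation \eqref{eq:DJL} reads $(H_c-\pd_x^2)\zeta=\mathcal{N}(\zeta,\zeta_z,\zeta_x)$, where $\mathcal{N}$ is smooth and has the quadratic part
$$\mathcal{N}_2=-\Bigl(\frac{m'}m\Bigr)'\zeta\zeta_z-\frac{m'}{2m}|\nabla\zeta|^2-c^{-2}\Bigl(\frac Nm\Bigr)'\zeta^2 .$$
Using the equation for $\phi$ and its derivative, we find for $c=c_0$ that
$$\int_0^1m\phi\,\mathcal{N}_2(\phi,\phi',0)\,dz=-\frac32\int_0^1\phi\,(m\phi'^2)'\,dz=\frac32\kappa .$$

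Put $\zeta=\eps^2Z(\eps x,z)$ and $\mathbf{z}=(Z,Z_z,\eps Z_X)$. The equation becomes
\begin{equation}
\label{eq:fixed}
\mathbf{z}=(1,\pd_z,\eps\pd_X)\,\mathcal{K}_\eps\bigl[\eps^{-4}\mathcal{N}(\eps^2\mathbf{z})\bigr],\qquad\mathcal{K}_\eps=\eps^2(H_c-\eps^2\pd_X^2)^{-1}.
\end{equation}
We work in the Banach algebra with the norm $\|\cosh(3X/4)\,\cdot\,\|_{H^6(\Omega)}$. The first two components of $\mathbf{z}$ are taken even in $X$, and the third odd.

On the ground state of $H_c$, the operator $\mathcal{K}_\eps$ equals $(1-\pd_X^2)^{-1}$. Its symbol is analytic in the strip $|\Im k|<1$. On the orthogonal complement, $H_c$ is uniformly positive. Elliptic regularity in $z$, with the parameter $\eps k$, shows that $(1,\pd_z,\eps\pd_X)\mathcal{K}_\eps=O(\eps^2)$ on this complement. Hence, in operator norm,
$$(1,\pd_z,\eps\pd_X)\mathcal{K}_\eps=(\phi,\phi',0)\,(1-\pd_X^2)^{-1}\int_0^1m\phi\,(\cdot)\,dz+O(\eps).$$

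At $\eps=0$, equation \eqref{eq:fixed} reduces to $\mathbf{z}=A(\phi,\phi',0)$ with $A-A''=\frac32\kappa A^2$. This is solved by $A=2Q/\kappa$. The linearization at this solution is invertible, because $1-(1-\pd_X^2)^{-1}6Q$ is a compact perturbation of the identity, and the only decaying solutions of $A-A''=6QA$ are the odd functions $\mathrm{const}\cdot Q'$. The contraction principle gives a solution of \eqref{eq:fixed} within $O(\eps)$ of this one, at which the linearization is still invertible. The Sobolev embedding yields the stated estimate.

Finally, for fixed $\eps$, replacing $c$ by $c+\delta\mathsf{C}_1$ changes only the lower-order terms of \eqref{eq:DJL}. It adds to \eqref{eq:fixed} a term that is smooth in $(\delta,\mathbf{z})$ and vanishes at $\delta=0$. The implicit function theorem gives the last assertion. \qed

\end{document}
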